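\documentclass[a4paper,11pt]{scrreprt}
\addtokomafont{disposition}{\rmfamily}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\sphere}{\mathbb{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\grad}{\operatorname{grad}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[chapter]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
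\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}
\title{New manifolds of positive sectional curvature in dimensions $8$ and $10$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\begin{center}\textbf{Abstract}\end{center}
We construct metrics of positive sectional curvature on two closed, simply connected manifolds. The first is the unit sphere bundle of $\RR\oplus T\CP^2$ and has dimension $8$. The second is the unit sphere bundle of $\Lambda^+\oplus T\sphere^4$ and has dimension $10$. Neither is homotopy equivalent to a rank one symmetric space or to a product.

The metrics have small fibers, and their horizontal distributions come from connections that mix the two summands. We show that positivity of the curvature follows from an inequality for the invariant measures of a flow covering the geodesic flow of the base. This inequality is then arranged by a generic small perturbation of the base.
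\end{abstract}

\tableofcontents

\addchap{Introduction}
The main obstacle in the study of positive sectional curvature has always been the shortage of examples. For several decades the simply connected examples of even dimension were the compact rank one symmetric spaces, Wallach's flag manifolds of dimensions $6$, $12$ and $24$, and one biquotient of dimension $6$ due to Eschenburg (see \cite{ziller}). Much of the work on manifolds with symmetry was undertaken in the hope of finding more. In even dimensions it produced obstructions instead. Hsiang and Kleiner \cite{hk} showed that a positively curved metric on $\sphere^2\times\sphere^2$ has no Killing field. Verdiani \cite{verdiani} showed that a simply connected, positively curved manifold of even dimension with an isometric action of cohomogeneity one is diffeomorphic to a rank one symmetric space. Spindeler \cite{spindeler} deformed the orbit spaces of nonnegatively curved $4$-manifolds with circle symmetry to positive curvature, and he proposed new examples as the ultimate aim of such deformations.

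The picture changed in 2026, when Brendle and Hung \cite{bh} found a positively curved metric on $\sphere^2\times\sphere^2$. Since then Guo, Fang and Lu have treated $\sphere^2\times\sphere^3$ and $\sphere^3\times\sphere^3$ \cite{gfl1}, \cite{gfl2}, Li and Petersen $\sphere^7\times\sphere^7$ \cite{lp}, and Ottenburger circle bundles over $\sphere^2\times\sphere^2$ \cite{ottenburger}. By other methods, positive curvature has been obtained on many exotic spheres, among them some of dimensions $8$ and $10$ (see \cite{hly}, \cite{gg}). The simply connected manifolds in these papers are all homotopy spheres or products of two spheres.

It is natural to ask whether positive curvature also occurs on manifolds that are twisted in an essential way. Our main theorem provides two of them. We write $S(E)$ for the unit sphere bundle of a Euclidean vector bundle $E$, and $\Lambda^+$ for the bundle of self-dual $2$-forms of $\sphere^4$.

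\begin{maintheorem}\label{main}
The following closed, simply connected manifolds admit Riemannian metrics of positive sectional curvature:
\begin{itemize}
\item[(a)] the $\sphere^4$-bundle $M^8=S(\RR\oplus T\CP^2)$ over $\CP^2$,
\item[(b)] the $\sphere^6$-bundle $M^{10}=S(\Lambda^+\oplus T\sphere^4)$ over $\sphere^4$.
\end{itemize}
Neither manifold is homotopy equivalent to a rank one symmetric space or to a product of closed manifolds of positive dimension.
\end{maintheorem}

As far as we know, every simply connected example of dimension $8$ or $10$ in the literature is homeomorphic to a rank one symmetric space. The manifold $M^8$ is the double of the tangent disk bundle of $\CP^2$, just as $\sphere^2\times\sphere^2$ is the double of the tangent disk bundle of $\CP^1$. It is spin and has Euler characteristic $6$. Both $M^8$ and $M^{10}$ carry cohomogeneity one actions, by $\mathsf{SU}(3)$ and $\mathsf{SO}(5)$ respectively, and by Verdiani's theorem a positively curved metric cannot be invariant under these. Our metrics are, however, invariant under the antipodal map of the fibers.

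\begin{corollary*}
The real projective bundles of $\RR\oplus T\CP^2$ and of $\Lambda^+\oplus T\sphere^4$ admit metrics of positive sectional curvature.
\end{corollary*}

The proof has three steps. In chapter \ref{background} we shrink the fibers of a sphere bundle, which reduces positive curvature to one inequality along the geodesics of the base. In chapter \ref{criterion} we consider connections for which this inequality holds except on a small family of planes. These planes are moved around by a flow, and we show that they can be removed if a certain second variation has positive integral against every invariant measure of the flow. In chapter \ref{examples} we compute the second variation for our two bundles. Its mean over a closed geodesic turns out to be the square of a function that has zeros. We do not try to remove the zeros. Instead we perturb the base so that the orbits of the flow drift slowly and none of them stays near the zeros forever. All computations are done by hand. The metrics are not explicit, since the perturbation comes from Sard's theorem and the parameters from compactness arguments.

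Several ingredients have predecessors. The inequality of chapter \ref{background} extends conditions of Strake and Walschap \cite{sw}, of Chaves, Derdzi\'nski and Rigas \cite{cdr}, and of Tapp \cite{tapp}, who included the variation of the fiber metric. Minimizing a second variation over nearby planes and correcting the result by a linear term is the scheme of Brendle and Hung \cite{bh}. A separate correction near the singular orbits appears in \cite{ottenburger}. On $\sphere^2\times\sphere^2$, the zeros of a second variation are treated by an anisotropic perturbation in \cite{second}, which is the closest precedent for our last step. The averaging of a perturbed periodic flow is classical, see \cite{moser}.

\chapter{Background from Riemannian submersions and flows}\label{background}
We assume familiarity with O'Neill's formulas, as presented in chapter 9 of \cite{besse}. The two lemmas of this chapter are general and do not refer to our examples.

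\section{Basic definitions}
We use $R_{vx}=[\nabla_v,\nabla_x]-\nabla_{[v,x]}$. For a unit vector $v$ the Jacobi operator on $v^\perp$ is $R_vx=R_{xv}v$. Bivectors of a Euclidean space carry the inner product for which $y\wedge X$ has length one if $y$ and $X$ are orthonormal. We identify them with skew endomorphisms by
$$(y\wedge X)z=\ip{y}{z}X-\ip{X}{z}y.$$
Then $[A,y\wedge X]=Ay\wedge X+y\wedge AX$, and the curvature operator $\cR$ satisfies $R_{vx}=-\cR(v\wedge x)$. A bivector $Y$ is decomposable if and only if $Y\wedge Y=0$.

Let $(B,g)$ be closed and positively curved. Let $E\to B$ be a Euclidean vector bundle with a metric connection $D$, and regard the curvature $F$ of $D$ as a $2$-form with values in $\Lambda^2E$. Given a unit vector $v\in TB$, let $\gamma$ be the geodesic with $\dot\gamma(0)=v$. We extend a bivector $Y\in\Lambda^2E_{\gamma(0)}$ to a $D$-parallel field along $\gamma$, and define a normal vector field $\varphi_Y$ along $\gamma$ by
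\begin{align}\label{phi}
\ip{\varphi_Y}{x}=-\ip{F(\dot\gamma,x)}{Y}.
\end{align}
A prime denotes the derivative along $\gamma$, which for vector fields is taken with the Levi-Civita connection. Such expressions are evaluated at $s=0$ unless stated otherwise.

\section{Sphere bundles with small fibers}
Let $\pi:M=S(E)\to B$ be the projection. We denote by $g_r$ the metric on $M$ for which $\pi$ is a Riemannian submersion, the horizontal spaces are those of $D$, and the fibers are round of radius $r$. The fibers are totally geodesic.

Let $v$ be as above and let $y,X\in E_{\gamma(0)}$ be orthonormal, so that $X$ is a vertical vector at $y$. Let $\Sigma(s,t)\in M$ be the $D$-parallel translate of $\cos(t)y+\sin(t)X$ along $\gamma$. For a symmetric $2$-tensor $k$ on $M$ write $\Sigma^*k=k_{ss}\,ds^2+2k_{st}\,ds\,dt+k_{tt}\,dt^2$ and set
$$L_k(v,X)=\big(\partial_s^2k_{tt}-2\partial_s\partial_tk_{st}+\partial_t^2k_{ss}\big)(0,0).$$

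\begin{lemma}\label{collapse}
Suppose that for all such $v,y,X$ the bivector $Y=y\wedge X$ satisfies
\begin{align}\label{inequality}
|\varphi_Y|^2-\ip{R_v^{-1}\varphi_Y'}{\varphi_Y'}-L_k(v,X)>0.
\end{align}
Then $g_r+\frac12r^4k$ has positive sectional curvature for all sufficiently small $r>0$.
\end{lemma}

\begin{proof}
We identify $(TM,g_r)$ isometrically with $(TM,g_1)$ by rescaling vertical vectors. We decompose a bivector of $M$ as $\sigma=\sigma_0+\sigma_1+\sigma_2$, where the index is the number of vertical factors. Curvature tensors are viewed as quadratic forms on bivectors.

First consider $g_r$. The vertical part of the bracket of two horizontal fields $v,x$ at $y$ is $-F(v,x)y$. Take an orthonormal frame with horizontal indices $i,j$ and vertical indices $\alpha,\beta$. O'Neill's formulas \cite[Theorem 9.28]{besse} describe the components of the curvature tensor according to the number of vertical indices:
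\begin{itemize}
\item none: the curvature $R^B$ of $B$, up to $O(r^2)$;
\item one: $r$ times a tensor independent of $r$;
\item two: a constant multiple of $F_{ij\alpha\beta}=\ip{F(e_i,e_j)}{e_\alpha\wedge e_\beta}$, plus $r^2$ times a tensor independent of $r$;
\item three: zero;
\item four: the curvature of a sphere of radius $r$.
\end{itemize}
Let $\sigma$ be a decomposable unit bivector. It satisfies the Pl\"ucker relations $\sigma_{i\alpha}\sigma_{j\beta}-\sigma_{i\beta}\sigma_{j\alpha}=\sigma_{ij}\sigma_{\alpha\beta}$. Since $F_{ij\alpha\beta}$ is skew in $\alpha,\beta$, all terms containing it are therefore $O(|\sigma_0||\sigma_2|)$. So the curvature of $\sigma$ with respect to $g_r$ is
\begin{align}\label{unperturbed}
R^B(\sigma_0)+r^{-2}|\sigma_2|^2+rP_1(\sigma_0,\sigma_1)+r^2P_2(\sigma_1)+O\big(|\sigma_0||\sigma_2|+r^2|\sigma_0|^2\big),
\end{align}
where $P_1$ is bilinear, $P_2$ is quadratic, and both are independent of $r$. The same formulas give
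$$P_1(v\wedge x,v\wedge X)=\pm\ip{\varphi_Y'}{x},\qquad P_2(v\wedge X)=\tfrac14|\varphi_Y|^2.$$
The sign will not matter.

Next we add $h=\frac12r^4k$. In this paragraph vectors are not rescaled and all estimates refer to $g_1$. By the Koszul formula, the Levi-Civita connection $\nabla^r$ of $g_r$ equals a connection $\nabla^0$ plus $r^2$ times a fixed tensor. Let
$$2C(a,b,c)=(\nabla^r_ah)(b,c)+(\nabla^r_bh)(a,c)-(\nabla^r_ch)(a,b).$$
The curvature tensor of $\tilde g=g_r+h$ is given by
\begin{align*}
\tilde g(\tilde R_{ab}c,d)={}&\tilde g(R^r_{ab}c,d)+(\nabla^r_aC)(b,c,d)-(\nabla^r_bC)(a,c,d)\\
&+\tilde g^{-1}\big(C(a,c,\cdot),C(b,d,\cdot)\big)-\tilde g^{-1}\big(C(b,c,\cdot),C(a,d,\cdot)\big).
\end{align*}
Here $C=O(r^4)$ and $\tilde g^{-1}=O(r^{-2})$. Hence the covariant curvature tensors of $\tilde g$ and $g_r$ differ by $r^4P_3+O(r^6)$, where $P_3$ consists of the terms linear in $k$, computed with $\nabla^0$. Along $\Sigma$ we have $\nabla^r_{\partial_s}\partial_s=\nabla^r_{\partial_t}\partial_t=0$. The vector $\nabla^r_{\partial_s}\partial_t=\nabla^r_{\partial_t}\partial_s$ is horizontal, because the fibers are totally geodesic, and it is $O(r^2)$. Thus $\partial_s$ and $\partial_t$ are $\nabla^0$-parallel along $\Sigma$, and the formula yields
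$$P_3(v\wedge X)=-\tfrac14L_k(v,X).$$
On rescaling, each vertical argument contributes a factor $r^{-1}$. The effect of $h$ is therefore to add to \eqref{unperturbed} the quantity
\begin{align}\label{added}
r^2P_3(\sigma_1)+O\big(r^3+r|\sigma_2|+|\sigma_2|^2\big).
\end{align}

Now suppose that for a sequence $r\to0$ there are decomposable unit bivectors $\sigma$ for which the sum of \eqref{unperturbed} and \eqref{added} is not positive. The bivector $\sigma_0$ is decomposable and $B$ is positively curved, so
$$|\sigma_0|^2+r^{-2}|\sigma_2|^2=O\big(r|\sigma_0|+r^2+|\sigma_0||\sigma_2|+r|\sigma_2|+|\sigma_2|^2\big).$$
It follows that $\sigma_0=O(r)$ and $\sigma_2=O(r^2)$. Along a subsequence $\sigma$ converges to some $v\wedge X$, and $\sigma_0/r$ converges as well. From $\sigma\wedge\sigma=0$ we get $\sigma_0\wedge\sigma_1=0$, so the latter limit has the form $v\wedge x$ with $x\perp v$. We drop the term $r^{-2}|\sigma_2|^2$, divide by $r^2$ and pass to the limit:
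$$\ip{R_vx}{x}\pm\ip{\varphi_Y'}{x}+\tfrac14|\varphi_Y|^2-\tfrac14L_k(v,X)\le0.$$
The first two terms add up to at least $-\frac14\ip{R_v^{-1}\varphi_Y'}{\varphi_Y'}$. This contradicts \eqref{inequality}.
\end{proof}

A field $S$ of quadratic forms on $\Lambda^2E$ defines a tensor $k$ on $M$ that vanishes on horizontal vectors and has $k(X,X)=S(y\wedge X)$. For this tensor
\begin{align}\label{vertical}
L_k(v,X)=S(Y)''.
\end{align}

\section{Averages along a flow}
\begin{lemma}\label{average}
Let $\cX$ be a vector field on a closed manifold and let $\Gamma$ be a smooth function. Suppose that $\int\Gamma\,d\mu>0$ for every probability measure $\mu$ invariant under the flow $\phi_s$ of $\cX$. Then there is a smooth function $u$ with $\Gamma-\cX^2u>0$.
\end{lemma}
\begin{proof}
For $T>0$ put
$$u=-\frac1{6T^2}\int_{-T}^T(T-|s|)^3\,\Gamma\circ\phi_s\,ds.$$
Two integrations by parts give
$$\Gamma-\cX^2u=\frac1{T^2}\int_{-T}^T(T-|s|)\,\Gamma\circ\phi_s\,ds.$$
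At each point the right side is the integral of $\Gamma$ against a probability measure, and every weak limit of such measures for $T\to\infty$ is invariant. Hence the right side is everywhere positive for large $T$.
\end{proof}

\chapter{\texorpdfstring{A criterion for positive curvature on $S(V\oplus TB)$}{A criterion for positive curvature}}\label{criterion}
Both bundles of Theorem \ref{main} have the form $V\oplus TB$, where $V$ consists of similarities of $TB$. A tangent vector $v$ then defines an infinitesimal rotation that turns each $p\in V$ towards $pv\in TB$. In section \ref{connection} we add a multiple of this rotation to the direct sum connection. If the multiple is constant, the first two terms of \eqref{inequality} vanish on the bivectors $p\wedge pv$. We let the multiple vary slightly and describe the effect to second order by a function $\Gamma$. In section \ref{removal} we show that only the averages of $\Gamma$ matter.

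\section{The connection and its second variation}\label{connection}
\begin{definition}
A triple $(g,\nabla,V)$ on a closed manifold $B$ is \textit{admissible} if
\begin{itemize}
\item[(i)] $g$ has positive sectional curvature,
\item[(ii)] $\nabla$ is a metric connection on $TB$ with totally skew torsion,
\item[(iii)] $V\subset\operatorname{End}(TB)$ is a nonzero $\nabla$-parallel subbundle with an inner product such that $|pv|=|p||v|$ for $p\in V$ and $v\in TB$.
\end{itemize}
\end{definition}
By (ii) the geodesics of $\nabla$ are those of $g$. Let $\cP$ be the manifold of pairs $(v,p)$ of unit vectors $v\in TB$ and $p\in V$ over the same point. Moving $v$ by the geodesic flow and $p$ by $\nabla$-parallel translation defines a flow on $\cP$. We denote its generator by $\cX$.

Put $E=V\oplus TB$. We call the bivectors in $V\wedge TB$ \textit{odd} and those in $\Lambda^2V\oplus\Lambda^2TB$ \textit{even}. For an orthonormal basis $p_i$ of $V$ let
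$$A(v)=\sum_ip_i\wedge p_iv.$$
The tensor $A$ is $\nabla$-parallel. For $(v,p)\in\cP$ we have
\begin{align}\label{A}
A(v)p=pv,\qquad A(v)(pv)=-p,\qquad\ip{A(x)}{p\wedge pv}=\ip{x}{v}.
\end{align}
Let $\cN_v$ be the span of the bivectors $p\wedge pv$ with $p\in V$. An odd bivector $\sum p_i\wedge x_i$ commutes with $A(v)$ exactly if $x_i=\sum_js_{ij}p_jv$ for a symmetric matrix $(s_{ij})$. Hence
\begin{align}\label{kernel}
\cN_v=\{W\text{ odd}\mid[A(v),W]=0\}.
\end{align}
Diagonalizing $(s_{ij})$ shows that the decomposable unit elements of $\cN_v$ are the bivectors $\pm p\wedge pv$ with $|p|=1$.

Now we fix a number $\lambda>0$, a smooth function $w$ on $B$, a field $S_0$ of quadratic forms on the even bivectors, and a field $S_1$ of bilinear forms pairing odd with even bivectors. For $\delta\ge0$ define
$$D^\delta=\nabla+(\lambda+\delta w)A,\qquad S^\delta(W+Z)=S_0(Z)+\delta S_1(W,Z),$$
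where $W$ is odd and $Z$ is even. Using $D^\delta$ in \eqref{phi}, we obtain quadratic forms
$$Q^\delta_v(Y)=|\varphi_Y|^2-\ip{R_v^{-1}\varphi_Y'}{\varphi_Y'}-S^\delta(Y)''$$
on the fibers of $\Lambda^2E$. Let $q_v$ be the restriction of $Q^0_v$ to $\cN_v^\perp$. Along a geodesic $\gamma$ we write $\psi$ for the component of $\grad w$ normal to $\dot\gamma$.

\begin{lemma}\label{expansion}
The quadratic form
$$(Y_0,\Xi)\mapsto\delta^{-2}Q^\delta_v(Y_0+\delta\Xi)$$
on $\cN_v\oplus\cN_v^\perp$ extends smoothly to $\delta=0$. At $\delta=0$ its value on $(0,\Xi)$ is $q_v(\Xi)$, and for $(v,p)\in\cP$ its value on $(p\wedge pv,\Xi)$ is
\begin{align}\label{limit}
\hat Q_{v,p}(\Xi)=|\varphi_\Xi+\psi|^2-\ip{R_v^{-1}(\varphi_\Xi+\psi)'}{(\varphi_\Xi+\psi)'}-\big(S_0(Z)+S_1(p\wedge p\dot\gamma,Z)\big)''.
\end{align}
Here $p$ is $\nabla$-parallel, $\Xi$ and $\varphi_\Xi$ are formed with $D^0$, and $Z$ is the even part of $\Xi$.
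\end{lemma}
\begin{proof}
If $p$ is $\nabla$-parallel along $\gamma$, then so is $p\wedge p\dot\gamma$. By \eqref{kernel} this field is also $D^\delta$-parallel for every $\delta$. The odd part of the curvature of $D^\delta$, evaluated on $v,x$, is
$$\delta\,dw(v)A(x)-\delta\,dw(x)A(v)+(\lambda+\delta w)A(\Tor(v,x)).$$
Since $\Tor(v,x)\perp v$, it follows from \eqref{A} that $\varphi_{p\wedge pv}=\delta\psi$. By linearity, the parallel extension of any $Y_0\in\cN_v$ is odd and independent of $\delta$, and $\varphi_{Y_0}$ is a constant multiple of $\delta\psi$. If $\Xi=W+Z$ is $D^\delta$-parallel, then along $\gamma$
$$S^\delta(Y_0+\delta\Xi)=\delta^2\big(S_0(Z)+S_1(Y_0,Z)\big)+\delta^3S_1(W,Z).$$
So every term of $Q^\delta_v(Y_0+\delta\Xi)$ is divisible by $\delta^2$, and the formulas follow.
\end{proof}

\begin{definition}\label{Gamma}
Suppose that $q_v$ is positive definite for all $v$. The \textit{second variation} of the data $(g,\nabla,V,\lambda,w,S_0,S_1)$ is the function on $\cP$ given by
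$$\Gamma(v,p)=\min\{\hat Q_{v,p}(\Xi)\mid\Xi=W+Z\in\cN_v^\perp,\ p\wedge pv\wedge Z=0\}.$$
\end{definition}
The bivectors $\Xi$ that occur here form a vector bundle over $\cP$, and $\hat Q_{v,p}$ is a polynomial of degree two with leading part $q_v$. Hence $\Gamma$ is smooth. It depends continuously on the data in the $C^\infty$ topology.

\section{Removing the remaining planes}\label{removal}
\begin{theorem}\label{thm criterion}
Let $(g,\nabla,V)$ be admissible and let $\lambda,w,S_0,S_1$ be as above. Suppose that
\begin{itemize}
\item[(i)] $q_v$ is positive definite for every unit vector $v$,
\item[(ii)] $\int\Gamma\,d\mu>0$ for every $\cX$-invariant probability measure $\mu$ on $\cP$.
\end{itemize}
Then $M=S(V\oplus TB)$ has a metric of positive sectional curvature that is invariant under $y\mapsto-y$.
\end{theorem}
\begin{proof}
The formula
\begin{align}\label{join}
y=\cos(\tau)\,p+\sin(\tau)\,pv
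\end{align}
identifies $\cP\times\,]0,\pi/2[$ with the complement of $S(V)\cup S(TB)$ in $M$. We first construct a tensor $k$ on $M$ such that, with respect to $D^0$,
\begin{align}\label{aim}
\Gamma(v,p)-L_k(v,\partial_\tau y)>0\qquad\text{for all }(v,p)\in\cP,\ 0\le\tau\le\pi/2.
\end{align}

By Lemma \ref{average} there are a function $u$ on $\cP$ and a constant $\alpha>0$ with $\Gamma-\cX^2u\ge\alpha$. Both $\Gamma$ and $\cX$ are invariant under $p\mapsto-p$, so we may take $u$ invariant too. Choose a smooth function $\chi:[0,\pi/2]\to[0,1]$ that vanishes near both ends and equals $1$ on so large an interval that
$$m(\tau)=\chi(\tau)\alpha-(1-\chi(\tau))\max|\Gamma|$$
has positive mean value $\overline m$. Let $\beta(\tau)$ solve $\partial_\tau^2\beta=m-\overline m$ with $\partial_\tau\beta(0)=0$. Then also $\partial_\tau\beta(\pi/2)=0$. Near the two ends $\beta$ is an affine function of $\tau^2$ and of $(\pi/2-\tau)^2$ respectively, so it is a smooth function on $M$. Therefore
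$$k=\chi(\tau)\,u(v,p)\,d\tau^2+\beta(\tau)\,\pi^*g$$
is a smooth tensor on $M$.

Let $0<\tau_0<\pi/2$ and $X=\partial_\tau y$. By \eqref{A}, the surface $\Sigma(s,t)$ used to define $L_k(v,X)$ is given by \eqref{join}, with $(v,p)$ following the flow of $\cX$ for time $s$ and with $\tau=\tau_0+t-\lambda s$. Hence $\Sigma^*k=\chi u\,(dt-\lambda\,ds)^2+\beta\,ds^2$. The vector field $\partial_s+\lambda\partial_t$ annihilates $\tau$, so
$$L_k(v,X)=(\partial_s+\lambda\partial_t)^2(\chi u)+\partial_t^2\beta=\chi\,\cX^2u+m-\overline m.$$
Consequently
$$\Gamma-L_k=\chi(\Gamma-\cX^2u)+(1-\chi)\Gamma-m+\overline m\ge\overline m>0.$$
By continuity this also holds for $\tau=0$ and $\tau=\pi/2$, which proves \eqref{aim}.

We claim that for small $\delta>0$ the connection $D^\delta$ and the tensor $S^\delta+\delta^2k$ satisfy \eqref{inequality}. Suppose not. By \eqref{vertical} there are then a sequence $\delta\to0$ and corresponding $v,y,X$ with
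\begin{align}\label{fails}
\delta^{-2}Q^\delta_v(y\wedge X)\le L_k(v,X).
\end{align}
The right side is computed with $D^\delta$. It is bounded, and it differs from the same quantity for $D^0$ by $O(\delta)$. Write $y\wedge X=Y_0+\delta\Xi$ with $Y_0\in\cN_v$ and $\Xi=W+Z\in\cN_v^\perp$. As $|Y_0|\le1$, Lemma \ref{expansion} and (i) show that $\Xi$ stays bounded. We pass to a subsequence along which $v,y,X$ and $\Xi$ converge.

In the limit $y\wedge X=Y_0$ is a decomposable unit element of $\cN_v$, so it equals $\pm p\wedge pv$ for a unit vector $p$. Both sides of \eqref{fails} are even in $v$ and in $X$. After changing the signs of $v$, $X$ and $p$ we may therefore assume that in the limit $y$ is given by \eqref{join} with $0\le\tau\le\pi/2$, that $X=\partial_\tau y$, and hence that $Y_0=p\wedge pv$.

Before passing to the limit we have $(Y_0+\delta\Xi)\wedge(Y_0+\delta\Xi)=0$. The terms with an odd number of factors from $V$ give $(Y_0+\delta W)\wedge Z=0$. In the limit this becomes $p\wedge pv\wedge Z=0$. So \eqref{fails} and Lemma \ref{expansion} yield
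$$\Gamma(v,p)\le\hat Q_{v,p}(\Xi)\le L_k(v,\partial_\tau y),$$
contrary to \eqref{aim}. This proves the claim.

We fix such a $\delta$ and apply Lemma \ref{collapse}. The metric $g_r$ and the tensors $S^\delta$ and $k$ are all invariant under $y\mapsto-y$.
\end{proof}

\chapter{\texorpdfstring{Sphere bundles over $\CP^2$ and $\sphere^4$}{Sphere bundles over CP2 and S4}}\label{examples}
In this chapter we prove Theorem \ref{main}. We start from the following admissible triples, in which $\nabla$ is the Levi-Civita connection, and the following functions $w$.
\begin{itemize}
\item[(a)] $B=\CP^2$ has the Fubini-Study metric with $1\le\sec\le4$ and complex structure $J$, and $V=\RR\id$. We take $w=|z_0|^2/|z|^2$ in homogeneous coordinates, so that $J\grad w$ is a nonzero Killing field.
\item[(b)] $B=\sphere^4\subset\RR^5$ is the unit sphere, and $V=\Lambda^+$ is regarded as a bundle of skew endomorphisms. We take for $w$ the restriction of $\ip{a}{\cdot}$, where $0\ne a\in\RR^5$.
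\end{itemize}
In section \ref{computation} we choose $S_0$ and $S_1$, verify condition (i) of Theorem \ref{thm criterion}, and compute the limit $\Gamma_0$ of the second variation for $\lambda\to0$. In section \ref{drift} we perturb $g$ and $\nabla$ so that all invariant averages of $\Gamma_0$ are bounded away from zero. The two results are combined in section \ref{conclusion}.

\section{Computation of the second variation}\label{computation}
We first describe $\psi$. In case (a) write $\psi=c\,J\dot\gamma+\psi_\perp$ with $\psi_\perp\perp J\dot\gamma$. The function $c=-\ip{J\grad w}{\dot\gamma}$ is constant along $\gamma$, and the Jacobi equation for the Killing field $J\grad w$ gives $\psi_\perp''=-\psi_\perp$. In case (b) the field $\psi$ is the component of $a$ orthogonal to the plane of the great circle $\gamma$, so $\psi'=0$.

\begin{proposition}\label{small lambda}
In both cases one can choose $S_0$ and $S_1$, depending on $\lambda$, such that $q_v$ is positive definite for small $\lambda$ and $\Gamma$ converges uniformly for $\lambda\to0$ to
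$$\Gamma_0(v,p)=\begin{cases}c^2+|\psi_\perp|^2-|\psi_\perp'|^2&\text{in case (a)},\\ \ip{a}{pv}^2&\text{in case (b)}.\end{cases}$$
\end{proposition}
The proof occupies the rest of this section.

\subsection{The part common to both cases}
Let $R^E$ be the curvature of $\nabla$ on $E$. For even $Z$ define $\Phi Z\in v^\perp$ and an even bivector $NZ$ by
$$\ip{\Phi Z}{x}=-\ip{R^E_{vx}}{Z},\qquad NZ=-[A(v),[A(v),Z]].$$
In each case we will exhibit a parallel symmetric bilinear form $\Theta$ on the even bivectors such that
\begin{align}
&\Theta\text{ is positive definite on the image of }N,\label{one}\\
&\Theta(Z,NZ)<0\text{ whenever }Z\ne0\text{ and }\Phi Z=0.\label{two}
\end{align}
By \eqref{two} we can fix $\kappa>0$ so small that $|\Phi Z|^2-\kappa\Theta(Z,NZ)$ is positive definite. The map $[A(v),\cdot\,]$ is skew and interchanges odd and even bivectors. By \eqref{kernel} it therefore maps the odd part of $\cN_v^\perp$ isomorphically onto the image of $N$. Together with \eqref{one} this shows that
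$$q^0(W+Z)=|\Phi Z|^2-\kappa\Theta(Z,NZ)+\kappa\Theta\big([A(v),W],[A(v),W]\big)$$
is positive definite on $\cN_v^\perp$. We set
$$S_0(Z)=-\frac{\kappa}{2\lambda^2}\Theta(Z,Z).$$

Let $\Xi=W+Z$ be $D^0$-parallel. Its derivatives with respect to $\nabla$ satisfy
\begin{align}\label{motion}
Z'=-\lambda[A(v),W],\qquad Z''=-\lambda^2NZ.
\end{align}
So $-S_0(Z)''$ equals the last two terms of $q^0$. The curvature of $D^0$ is $R^E_{vx}+\lambda^2[A(v),A(x)]$, which is even and $\nabla$-parallel. Hence $\varphi_\Xi=\Phi Z+O(\lambda^2|\Xi|)$ and $\varphi_\Xi'=O(\lambda|\Xi|)$. It follows that $q_v\to q^0$, and in particular $q_v$ is positive definite for small $\lambda$.

We will choose $S_1$ so that $S_1(p\wedge p\dot\gamma,Z)''$ converges to a linear form $\ell(Z)$ for $\lambda\to0$. Then by \eqref{limit} the coefficients of $\hat Q_{v,p}$ converge to those of
\begin{align}\label{model}
q^0(\Xi)+2\ip{\Phi Z}{\psi}-\ell(Z)+|\psi|^2-\ip{R_v^{-1}\psi'}{\psi'},
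\end{align}
uniformly on $\cP$. Since $q^0$ is positive definite, $\Gamma$ converges uniformly to the minimum of \eqref{model} under the constraint $p\wedge pv\wedge Z=0$.

To write down $S_1$ we associate with an odd bivector $W$ the vector $\xi(W)\in TB$ defined by $\ip{\xi(W)}{x}=\ip{W}{A(x)}$. By \eqref{A} we have $\xi(p\wedge pv)=v$.

\subsection{\texorpdfstring{The case of $\CP^2$}{The case of CP2}}
Here the even bivectors are those of $TB$. Let $z\in v^\perp$ be the contraction of $Z$ with $v$. Then
$$NZ=v\wedge z,\qquad\ip{\Phi Z}{x}=\ip{\cR(v\wedge x)}{Z}.$$
In an orthonormal basis $v,Jv,n,Jn$ the K\"ahler form is $\omega=v\wedge Jv+n\wedge Jn$, and
\begin{align}\label{fubini}
\begin{split}
\cR(v\wedge Jv)&=4\,v\wedge Jv+2\,n\wedge Jn,\\
\cR(v\wedge n)&=v\wedge n+Jv\wedge Jn,\\
\cR(v\wedge Jn)&=v\wedge Jn-Jv\wedge n.
\end{split}
\end{align}
We take
$$\Theta(Z,Z)=\ip{\cR Z}{Z}-\tfrac12|Z|^2.$$
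Condition \eqref{one} holds because $\sec\ge1$. If $\Phi Z=0$, then $\Theta(Z,NZ)=-\frac12|z|^2$. If in addition $z=0$, then \eqref{fubini} shows that $Z$ is also orthogonal to $n\wedge Jn$, $Jv\wedge Jn$ and $Jv\wedge n$, and so $Z=0$. This proves \eqref{two}.

Now let
$$S_1(W,Z)=-\frac8{\lambda^2}\ip{\grad w}{J\xi(W)}\ip{\omega}{Z}-2\ip{\xi(W)\wedge\grad w}{Z}.$$
Along $\gamma$ we have
$$S_1(p\wedge p\dot\gamma,Z)=-8\lambda^{-2}c\,\ip{\omega}{Z}-2\ip{\dot\gamma\wedge\psi}{Z}.$$
Using \eqref{motion} and $\psi''=-\psi_\perp$, we find
$$\ell(Z)=8c\ip{z}{Jv}+2\ip{z}{\psi_\perp}=2\ip{R_vz}{\psi}.$$
The constraint says that $Z=v\wedge z$, and then $\Phi Z=R_vz$. So the linear terms in \eqref{model} cancel. The minimum is attained at $\Xi=0$ and equals $c^2+|\psi_\perp|^2-|\psi_\perp'|^2$.

\begin{remark}
Condition \eqref{two} uses that the bivectors $v\wedge x$ and $\cR(v\wedge x)$ together span $\Lambda^2TB$. This fails on $\sphere^4$, which is why we use a larger bundle $V$ there.
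\end{remark}

\subsection{\texorpdfstring{The case of $\sphere^4$}{The case of S4}}
Given $(v,p)$, we identify the tangent space with the quaternions in such a way that $v=1$, that $V$ has as orthonormal basis the left multiplications $p_1,p_2,p_3$ by the three imaginary units, and that $p=p_1$. Put $n_i=p_iv$. With $(i,j,k)$ running through the cyclic permutations of $(1,2,3)$, we write
$$Z=Z_V+Z_T,\qquad Z_V=\sum\zeta_i\,p_j\wedge p_k,\qquad Z_T=\sum\big(\eta_i\,n_j\wedge n_k+z_i\,v\wedge n_i\big).$$
We regard $\zeta,\eta,z$ as vectors in $\RR^3$, and we identify $v^\perp$ with $\RR^3$ by means of the $n_i$.

A bivector of $TB$ acts on $V$ by the commutator. This defines a parallel map $\rho:\Lambda^2TB\to\Lambda^2V$. Left multiplication by the $i$-th imaginary unit is $v\wedge n_i+n_j\wedge n_k$, and its commutator with $p_j$ is $2p_k$. Right multiplication is $v\wedge n_i-n_j\wedge n_k$, and it commutes with $V$. Hence
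$$\rho(v\wedge n_i)=\rho(n_j\wedge n_k)=p_j\wedge p_k.$$
We have $R^E_{vx}=-v\wedge x-\rho(v\wedge x)$. Also $A(v)$ maps $p_i$ to $n_i$, $n_i$ to $-p_i$ and $v$ to $0$. Therefore
$$\Phi Z=\zeta+z,\qquad N(\zeta,\eta,z)=\big(2(\zeta-\eta),\,2(\eta-\zeta),\,z\big).$$
We take
\begin{align*}
\Theta(Z,Z)&=|3Z_V+2\rho(Z_T)|^2+2|Z_T|^2-|\rho(Z_T)|^2\\
&=|3\zeta+2\eta+2z|^2+|\eta-z|^2.
\end{align*}
The first expression shows that $\Theta$ is independent of $v$ and parallel. On the image of $N$ we have $\eta=-\zeta$, so there $\Theta(Z,Z)=|\zeta+2z|^2+|\zeta+z|^2$. This gives \eqref{one}. Further
\begin{align}\label{theta}
\Theta(Z,NZ)=2\ip{3\zeta+2\eta+2z}{\zeta-\eta+z}+\ip{\eta-z}{2\eta-2\zeta-z}.
\end{align}
For $\zeta=-z$ this equals $-\big(2|\eta|^2-\ip{\eta}{z}+|z|^2\big)$, which gives \eqref{two}.

Now let
$$S_1(W,Z)=-\frac1{\lambda^2}\big\langle2\,\xi(W)\wedge\grad w+4\kappa\,\rho(\xi(W)\wedge\grad w),\,Z\big\rangle.$$
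Since $\dot\gamma\wedge\grad w=\dot\gamma\wedge\psi$ is parallel, \eqref{motion} gives
$$\ell(Z)=2\ip{\psi}{z}+8\kappa\ip{\psi}{\zeta-\eta}.$$
The constraint $p_1\wedge n_1\wedge Z=0$ means that $\zeta_1=\eta_1=z_2=z_3=0$. The odd part of $\Xi$ enters \eqref{model} only through a nonnegative term, so we may take $W=0$. By \eqref{theta}, the expression \eqref{model} then becomes
$$\psi_1^2+(1-5\kappa)z_1^2+\sum_{i=2,3}\Big((\zeta_i+\psi_i)^2-\kappa(\zeta_i-\eta_i)(6\zeta_i+2\eta_i+8\psi_i)\Big).$$
This is $\psi_1^2+q^0(\tilde Z)$, where $\tilde Z$ is obtained from $Z$ by adding $\psi_i$ to both $\zeta_i$ and $\eta_i$ for $i=2,3$. The minimum is attained at $\tilde Z=0$ and equals $\psi_1^2=\ip{a}{pv}^2$. This completes the proof of Proposition \ref{small lambda}.\hfill$\square$

\section{Perturbing the geodesic flow}\label{drift}
In both cases the geodesics of $B$ are simply closed and have a common length. The oriented geodesics form a closed, connected, real analytic manifold $\cO$ of dimension $6$, on which the isometry group acts transitively. The tangent space $T_\gamma\cO$ consists of the normal Jacobi fields along $\gamma$, and
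$$\Omega(I_1,I_2)=\ip{I_1'}{I_2}-\ip{I_1}{I_2'}$$
is a symplectic form. For a function $H$ on $\cO$ define the vector field $I_H$ by $\Omega(I_H,\cdot)=dH$. For a function $f$ on $B$ let $\hat f(\gamma)$ be the mean value of $f$ along $\gamma$.

\begin{lemma}\label{generic}
Let $C\subset\cO$ be the zero set of a real analytic function that does not vanish identically. Then there is $f\in C^\infty(B)$ such that no integral curve of $I_{\hat f}$ is contained in $C$.
\end{lemma}
\begin{proof}
Let $H_1,H_2,\dots$ be the given function together with its iterated derivatives along a basis of the vector fields induced by the isometry group. By analyticity, each point of $C$ lies on one of the hypersurfaces
$$C_j=\{H_j=0,\ dH_j\ne0\}.$$
An integral curve in $C$ meets some $C_j$ at uncountably many times. One of these times is an accumulation point of the others, and there $H_j$ vanishes to infinite order along the curve. So it is enough to find $f$ such that for no $j$ and no $\gamma\in C_j$ we have
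\begin{align}\label{jets}
\big((I_{\hat f})^lH_j\big)(\gamma)=0\qquad\text{for }l=1,\dots,6.
\end{align}

We need a supply of variations. Let $I_1,I_2\in T_\gamma\cO$ be nonzero and let $m\ge1$. Choose a point of $\gamma$ at which neither Jacobi field vanishes. Near this point choose a function $\nu$ that vanishes on $\gamma$ and has $d\nu(I_1)\ne0$ and $d\nu(I_2)\ne0$. Let $\chi\ge0$ be a bump function with small support at the point, and put $h=\chi\nu^m$. All derivatives of $\hat h$ of order less than $m$ vanish at $\gamma$. Moreover
\begin{align}\label{variation}
d^m\hat h(I_1,\dots,I_1,I_2)\ne0,
\end{align}
because this number is the mean value along $\gamma$ of $m!\,\chi\,d\nu(I_1)^{m-1}d\nu(I_2)$, a nonzero function that does not change sign.

The finite dimensional subspaces of $C^\infty(B)$ that are invariant under the isometry group span a dense subspace. Hence there is one such space $\cF$ for which the $6$-jets of the functions $\hat h$, $h\in\cF$, at a given point of $\cO$ exhaust those with $h\in C^\infty(B)$. By homogeneity this holds at every point. So for $m\le6$ the function $h$ above can be replaced by an element of $\cF$.

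Fix $j$. By the case $m=1$ the map $f\mapsto I_{\hat f}(\gamma)$ from $\cF$ to $T_\gamma\cO$ is onto. Therefore the pairs $(f,\gamma)\in\cF\times C_j$ with $I_{\hat f}(\gamma)=0$ form a submanifold of codimension $6$. At any other pair, take $h$ as above for $I_1=I_{\hat f}(\gamma)$ and $I_2=I_{H_j}(\gamma)$, and replace $f$ by $f+th$. The field $I_{\hat h}$ vanishes to order $m-1$ at $\gamma$, and $I_{\hat h}H_j=-I_{H_j}\hat h$. Thus at $t=0$ the $t$-derivative of the left side of \eqref{jets} is zero for $l<m$, and for $l=m$ it is the negative of \eqref{variation}. Taking $m=1,\dots,6$, we see that the six equations \eqref{jets} are independent. So the remaining solutions also form a submanifold of codimension $6$.

Since $\dim C_j=5$, both submanifolds have dimension less than $\dim\cF$. Their projections to $\cF$ have measure zero. Almost every $f\in\cF$ avoids these projections for all $j$.
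\end{proof}

Let $g_\epsilon=e^{2\epsilon f}g$, where $f$ will be chosen below. In case (a) let $\nabla^\epsilon$ be the Levi-Civita connection of $g_\epsilon$. In case (b) we also have to move $p$. For this we fix $b\in\RR^5$, neither parallel nor orthogonal to $a$, denote its tangential part by $b^T$, and define
$$g_\epsilon(\nabla^\epsilon_vx_1,x_2)=g_\epsilon(\nabla^{g_\epsilon}_vx_1,x_2)+\sqrt\epsilon\,\operatorname{vol}_g(b^T,v,x_1,x_2).$$
The bundle $V\subset\operatorname{End}(TB)$ depends only on the conformal class and the orientation, and every metric connection preserves it. So $(g_\epsilon,\nabla^\epsilon,V)$ is admissible for small $\epsilon>0$. Rescaling unit vectors, we regard the generators $\cX_\epsilon$ of the associated flows as vector fields on the fixed manifold $\cP$. They converge to $\cX$ for $\epsilon\to0$.

\begin{proposition}\label{measures}
There are $f\in C^\infty(B)$ and $\alpha>0$ such that $\int\Gamma_0\,d\mu\ge\alpha$ for all sufficiently small $\epsilon>0$ and all $\cX_\epsilon$-invariant probability measures $\mu$ on $\cP$.
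\end{proposition}
\begin{proof}
In case (a) let $C\subset\cO$ be the zero set of $c$. In case (b) let $a^\perp$ and $b^\perp$ be the components of $a$ and $b$ orthogonal to the plane of $\gamma$, and let $C$ be the zero set of $\ip{a^\perp}{b^\perp}\,|a^\perp\wedge b^\perp|^2$. Both functions are analytic and not identically zero. We choose $f$ by Lemma \ref{generic}.

By weak compactness it suffices to show that $\int\Gamma_0\,d\mu>0$ whenever $\mu$ is a weak limit of $\cX_\epsilon$-invariant probability measures $\mu_\epsilon$ along a sequence $\epsilon\to0$. Such a limit is $\cX$-invariant.

We first show that the image $\bar\mu$ of $\mu$ in $\cO$ is invariant under $I_{\hat f}$. A geodesic of $g_\epsilon$, parametrized by $g$-arc length, has $g$-acceleration $\epsilon(\grad f)^\perp$. Let $H$ be a smooth function on $\cO$, pulled back to $\cP$. At a point with $v=\dot\gamma(s)$ we then have
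$$\cX_\epsilon H=\epsilon\,e^{-\epsilon f}\,dH(I^s),$$
where $I^s$ is the Jacobi field along the $g$-geodesic $\gamma$ that vanishes at $s$ and has derivative $(\grad f)^\perp$ there. The integral of $\cX_\epsilon H$ against $\mu_\epsilon$ is zero. Dividing by $\epsilon$ and passing to the limit gives $\int dH(I^s)\,d\mu=0$. Since $\mu$ is $\cX$-invariant, we may replace $I^s$ here by its mean value over $s$. Now $\Omega(I^s,I)=df(I(s))$ for every $I\in T_\gamma\cO$, and the mean value of the right side is $d\hat f(I)$. So the mean value of $I^s$ is $I_{\hat f}$. Thus $\int I_{\hat f}H\,d\bar\mu=0$ for all $H$, as claimed.

The support of $\bar\mu$ is therefore a nonempty union of integral curves of $I_{\hat f}$. By the choice of $f$,
\begin{align}\label{support}
\operatorname{supp}\bar\mu\not\subset C.
\end{align}

\textit{Case (a).} From $\psi_\perp''=-\psi_\perp$ we get $\Gamma_0=c^2-\frac12\cX^2|\psi_\perp|^2$. Hence $\int\Gamma_0\,d\mu=\int c^2\,d\bar\mu$, which is positive by \eqref{support}.

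\textit{Case (b).} Under the flow of $\cX$ the vector $n=pv\in\RR^5$ is constant. The orbits of $\cX$ thus correspond to the pairs $(\gamma,n)$, where $n$ is a unit vector in the $3$-dimensional orthogonal complement of the plane of $\gamma$. For a smooth function $H$ of such pairs, the definition of $\nabla^\epsilon$ gives
$$\cX_\epsilon H=\sqrt\epsilon\,\mathcal YH+O(\epsilon),$$
where the flow of $\mathcal Y$ fixes $\gamma$ and rotates $n$ about $b^\perp$ with angular speed $|b^\perp|$. Dividing by $\sqrt\epsilon$, we see as before that the image $\tilde\mu$ of $\mu$ in the space of pairs is $\mathcal Y$-invariant.

By \eqref{support} there is a pair $(\gamma,n)\in\operatorname{supp}\tilde\mu$ with $\gamma\notin C$. The support contains its entire $\mathcal Y$-orbit. If $n$ is parallel to $b^\perp$, then $\ip{a}{n}\ne0$, since $\ip{a^\perp}{b^\perp}\ne0$. Otherwise the span of the orbit of $n$ contains the plane of rotation. This plane is not orthogonal to $a$, since $a^\perp\wedge b^\perp\ne0$. In either case $\Gamma_0=\ip{a}{n}^2$ does not vanish identically on $\operatorname{supp}\tilde\mu$, so its integral is positive.
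\end{proof}

\section{\texorpdfstring{Proof of Theorem \ref{main}}{Proof of the main theorem}}\label{conclusion}
\subsection{The metrics}
Take $f$ and $\alpha$ from Proposition \ref{measures}. Neither they nor the flows $\cX_\epsilon$ depend on $\lambda$. By Proposition \ref{small lambda} we can fix $\lambda$, $S_0$ and $S_1$ such that, for the unperturbed triple, $q_v$ is positive definite and $|\Gamma-\Gamma_0|<\alpha/2$. We keep $\lambda$, $w$ and the tensors $S_0,S_1$, and pass to $(g_\epsilon,\nabla^\epsilon,V)$. Both properties are open, so they persist for small $\epsilon>0$. For such $\epsilon$ every $\cX_\epsilon$-invariant probability measure satisfies
$$\int\Gamma\,d\mu>\int\Gamma_0\,d\mu-\alpha/2\ge\alpha/2.$$
Theorem \ref{thm criterion} now gives positively curved metrics on $M^8$ and $M^{10}$. They are invariant under $y\mapsto-y$, which proves the corollary as well.

\subsection{The topology}
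Both manifolds are simply connected, since their bases and fibers are. The Euler classes of the two vector bundles vanish for dimensional reasons. By the Gysin sequence, $\pi^*$ is therefore split injective, the cohomology is torsion free, and the Poincar\'e polynomials are
$$(1+t^2+t^4)(1+t^4)\qquad\text{and}\qquad(1+t^4)(1+t^6).$$
No rank one symmetric space has these Betti numbers. For the characteristic classes we use $TM\oplus\RR\cong\pi^*(V\oplus TB\oplus TB)$.

Suppose that $M^8$ is homotopy equivalent to a product of two closed manifolds of positive dimension. The factors are simply connected, so their Poincar\'e polynomials have no linear term. These polynomials must then be $1+t^2+t^4$ and $1+t^4$. A simply connected $4$-manifold with $b_2=1$ is not spin. On the other hand $w_2(M^8)=2\pi^*w_2(\CP^2)=0$. This contradicts the homotopy invariance of $w_2$.

If $M^{10}$ were homotopy equivalent to such a product, the factors would have $b_1=b_2=0$ and torsion free cohomology. They would then be homotopy spheres of dimensions $4$ and $6$. But $p_1(M^{10})=\pi^*p_1(\Lambda^+)$ is four times a generator of $H^4(M^{10};\ZZ)$, while $p_1(\sphere^4\times\sphere^6)=0$. This is impossible, since $p_1$ modulo $3$ is a homotopy invariant by a theorem of Wu (see \cite[\S19]{ms}). The proof of Theorem \ref{main} is complete.\hfill$\square$

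\end{document}
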